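\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{que}[thm]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathcal{C}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{\scshape On the weighted intersection of infinite matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We extend the {\sl weighted matroid intersection theorem} of Edmonds and Frank to matroids of arbitrary cardinality, each of which is finitary or cofinitary. The weights are natural numbers and need only be bounded on each cocircuit. Neither integrality nor this boundedness can be dropped.

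The case of unit weights, which is proved along the way, contains the intersection conjecture of Nash-Williams for finitary matroids.

As an application, we obtain a minimum-cost version of the infinite Menger theorem of Aharoni and Berger.
\end{abstract}

\section{Introduction}

Aharoni and Berger~\cite{AB} proved that any two vertex sets of a graph are joined by disjoint paths from which one can select a separator, one vertex from each path. Aigner-Horev, Carmesin and Fr\"ohlich~\cite{ACF} showed that this theorem follows from a conjecture of Nash-Williams on infinite matroids. In finite optimization, Menger's theorem and the matroid intersection theorem are the unweighted cases of two stronger results, namely minimum-cost flow duality and weighted matroid intersection. This paper proves infinite versions of both.

Matroids are understood in the sense of~\cite{axioms}. A matroid is \emph{finitary} if its circuits are finite, and \emph{cofinitary} if its cocircuits are finite. Two matroids $M_1,M_2$ on $E$ have the \emph{intersection property} if some common independent set has a partition $J_1\cup J_2$ with $\cl_{M_1}(J_1)\cup\cl_{M_2}(J_2)=E$.

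\begin{con}[Nash-Williams, see~\cite{AZ}]\label{con:NW}
Any two finitary matroids on a common ground set have the intersection property.
\end{con}

Aharoni and Ziv~\cite{AZ} settled the case where one matroid is a countable direct sum of finite-rank matroids. Jo\'o proved the conjecture for countable ground sets~\cite{JooNW}, and extended this to direct sums of finitary and cofinitary matroids~\cite{JooPC}. On ground sets of any size, a finitary and a cofinitary matroid have the intersection property~\cite{ACF}. Alam~\cite{Alam} has announced a proof of Conjecture~\ref{con:NW} by nonstandard analysis; we make no use of it. For arbitrary matroids the property was claimed in~\cite{vdZ}, but a recent preprint~\cite{OpenAI} gives a countable counterexample.

We now state the weighted problem, with $0\in\N$. For $u\colon E\to\N$, write $\{u\ge k\}$ for the set of all $e\in E$ with $u(e)\ge k$, and use similar notation for other conditions. A \emph{splitting} of $w\colon E\to\N$ is a pair $w_1,w_2\colon E\to\N$ with $w_1+w_2=w$. It \emph{certifies} a common independent set $I$ if
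\begin{equation}\label{eqn:cert}
\{w_i\ge k\}\subseteq\cl_{M_i}\bigl(I\cap\{w_i\ge k\}\bigr)\qquad\text{for } i=1,2 \text{ and all } k\ge1 .
\end{equation}
The weighted matroid intersection theorem~\cite{Edmonds}, in Frank's form~\cite{Frank}, says that {\sl if $E$ is finite, then the common independent sets of maximum weight are those certified by some splitting.} Condition~\eqref{eqn:cert} does not mention total weights, so it remains meaningful for infinite $E$. For $w\equiv1$, a certified set exists precisely when the intersection property holds.

The closest earlier weighted result known to us is due to Aharoni, Berger, Georgakopoulos and Spr\"ussel~\cite{ABGS}. They showed that a graph whose edge weights take finitely many rational values has a strongly maximal weighted matching. For bipartite graphs, this concerns two partition matroids.

\subsection{Our results}

\begin{thm}\label{thm:main}
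Let $M_1$ and $M_2$ be matroids on a common ground set $E$ of any cardinality, each finitary or cofinitary. Let $w\colon E\to\N$ be bounded on every cocircuit of $M_1$ and on every cocircuit of $M_2$. Then some common independent set is certified by a splitting of $w$.
\end{thm}

If both matroids are cofinitary, then $w$ is arbitrary. For matchings in a bipartite graph, the hypothesis says that the weights are bounded at each vertex.

Certified sets are optimal in a strong sense. Below, sums of weights take values in $[0,\infty]$.

\begin{cor}\label{thm:strong}
Under the hypotheses of Theorem~\ref{thm:main} there is a common independent set $I$ such that $w(I'\sm I)\le w(I\sm I')$ for every common independent set $I'$. If $w$ is allowed to take non-negative real values, then for each $\varepsilon>0$ there is an $I$ such that $w(I'\sm I)\le w(I\sm I')+\varepsilon|I\sm I'|$ for every $I'$.
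\end{cor}

Our main application adds costs to the infinite Menger theorem. For a path $P$, we write $c(P)$ for the sum of $c$ over its edges and $y(P)$ for the sum of $y$ over its vertices.

\begin{thm}\label{thm:menger}
Let $G$ be a graph, let $S,T\subseteq V(G)$, let $c\colon E(G)\to\N$ and let $K\in\N$. Then there are a set $\L$ of disjoint $S$--$T$ paths and a function $y\colon V(G)\to\N$ such that
\begin{enumerate}[\rm(i)]
\item $c(P)+y(P)\ge K$ for every $S$--$T$ path $P$;
\item equality holds for every $P\in\L$;
\item every vertex $v$ with $y(v)>0$ lies on a path in $\L$.
\end{enumerate}
\end{thm}

These are the complementary slackness conditions for choosing disjoint paths when each path earns $K$ and pays its cost. The case $K=1$, $c\equiv0$ is the Aharoni--Berger theorem for undirected graphs, which our proof does not use.

Theorem~\ref{thm:main} has two ingredients. The first, and shorter, is a transfinite primal--dual method. Finite reductions of weighted to unweighted intersection appear in~\cite{HKK,DG}. Call a matroid \emph{mixed} if it is the direct sum of a finitary and a cofinitary matroid.

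\begin{thm}\label{thm:reduction}
Let $M_1,M_2$ be mixed matroids on $E$. Suppose that any $N_1,N_2$ on a common subset of $E$, with $N_i$ a direct sum of minors of $M_i$, have the intersection property. Then every $w\colon E\to\N$ that is bounded on each cocircuit of $M_1$ and of $M_2$ has a splitting that certifies some common independent set.
\end{thm}

By Jo\'o's theorem~\cite{JooPC}, this applies to all countable mixed matroids. The second ingredient removes countability.

\begin{thm}\label{thm:finitary}
Conjecture~\ref{con:NW} holds for ground sets of every cardinality.
\end{thm}

Theorem~\ref{thm:finitary} is deduced from the countable case. The proof uses a forcing extension as a tool, but the result is a theorem of ZFC. Finally, both hypotheses on the weights are needed.

\begin{pro}\label{thm:sharp}
The first assertion of Corollary~\ref{thm:strong} fails for arbitrary $w\colon E\to\N$. It also fails for positive real weights taking only three values. In both cases there is a counterexample with two countable finitary partition matroids.
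\end{pro}

Section~\ref{sec:pre} collects notation and basic lemmas. Section~\ref{sec:menger} derives Theorem~\ref{thm:menger} from Theorem~\ref{thm:main}. Theorem~\ref{thm:reduction} is proved in Section~\ref{sec:weighted}, and Theorems~\ref{thm:finitary} and~\ref{thm:main} in Section~\ref{sec:cardinal}. Section~\ref{sec:weights} contains the proofs of Corollary~\ref{thm:strong} and Proposition~\ref{thm:sharp}.

\section{Preliminaries}\label{sec:pre}

We write $M|U$ for restriction and $M.U=M/(E\sm U)$ for contraction onto $U$. A set is \emph{independent over} $Y$ if it is independent in $M/Y$. For finite $F$, let $\rk_M(F\mid A)$ be the rank of $F\sm A$ in $M/A$. Comparing ranks gives:
\begin{equation}\label{eqn:rank}
\text{if } e\in\cl_M(F\cup A) \text{ and } \rk_M(F\mid A+e)=\rk_M(F\mid A), \text{ then } e\in\cl_M(A).
\end{equation}

A \emph{pair} $(M,N)$ consists of two matroids on a common ground set $E$. Following~\cite{AZ}, call $U\subseteq E$ a \emph{wave} of $(M,N)$ if some $J\subseteq U$ spans $U$ in $M$ and is independent in $N.U$. Such a $J$ is a \emph{witness}, and it can be shrunk to a base of $M|U$.

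A \emph{hindrance} is a triple $(U,J,x)$ in which $J$ is a base of $M|U$, $x\in U\sm J$, and $J+x$ is independent in $N.U$. A pair with a hindrance is \emph{hindered}, and otherwise \emph{unhindered}. A pair without non-empty waves is unhindered. A pair is \emph{matchable} if some base of $N$ is independent in $M$.

\begin{lem}\label{thm:override}
If $J$ is independent in $N.U$ and $J'$ is independent in $N.U'$, then $J'\cup(J\sm U')$ is independent in $N.(U\cup U')$.
\end{lem}
\begin{proof}
Let $R=E\sm(U\cup U')$. Then $J\sm U'$ is independent over $R$, and $J'$ is independent over $R\cup(J\sm U')\subseteq E\sm U'$.
\end{proof}

The following facts are standard; see~\cite{AZ,BC,JooPC}.

\begin{lem}\label{thm:waves}
Let $(M,N)$ be a pair.
\begin{enumerate}[\rm(i)]
\item It has the intersection property if and only if it has a wave $U$ such that $E\sm U$ is a wave of $(N,M)$.
\item If it has the intersection property and is unhindered, then it is matchable.
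\item It has a largest wave $W$, and $(M/W,N\sm W)$ has no non-empty wave.
\item If it has the intersection property, then so does $(N^*,M^*)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Given the two waves, choose witnesses $J_1$ and $J_2$ that are bases of $M|U$ and $N|(E\sm U)$. Their union is common independent, as required. Conversely, given $J_1\cup J_2$, take $U=\cl_M(J_1)$.

(ii) With this notation, $J_1$ spans $N.U$, since otherwise it is part of a hindrance. So $J_1\cup J_2$ is a base of $N$.

(iii) Well-order the waves and take from each witness its elements outside all earlier waves. These elements span the union $W$ of all waves in $M$, by induction. They are independent in $N.W$, as one sees by considering the first wave that meets a supposed circuit. If $U$ is a wave of $(M/W,N\sm W)$, then the two witnesses together show that $W\cup U$ is a wave of $(M,N)$. Hence $U=\emptyset$.

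(iv) If $J$ witnesses that $U$ is a wave of $(M,N)$, then $U\sm J$ witnesses that $U$ is a wave of $(N^*,M^*)$. Now apply (i).
\end{proof}

\begin{thm}[Jo\'o~\cite{JooNW,JooPC}]\label{thm:joo}
Any two mixed matroids on a common countable ground set have the intersection property.
\end{thm}

We also need a Cantor--Bernstein theorem of Jo\'o~\cite{JooCB}. For completeness we give a proof, which uses Fleiner's fixed-point method~\cite{Fleiner}.

\begin{lem}\label{thm:CB}
Let $I_1,I_2$ be common independent sets of mixed matroids $N_1,N_2$. Then some common independent set spans $I_1$ in $N_1$ and $I_2$ in $N_2$.
\end{lem}
\begin{proof}
Given a linear order of the ground set of a matroid, its \emph{greedy set} consists of the elements not spanned by their predecessors. For a finitary matroid and a well-order, this is a base. For a cofinitary matroid and a reversed well-order, it is the complement of the greedy set of the dual in the opposite order, so it is again a base. Thus each $N_i$ has an order in which the greedy set of every minor is a base of that minor.

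After contracting $I_1\cap I_2$, we may assume that $I_1$ and $I_2$ are disjoint. For $A\subseteq I_1$, let $\varphi(A)$ be the greedy set of $(N_2/A)|I_2$. For $B\subseteq I_2$, let $\psi(B)$ be the greedy set of $(N_1/B)|I_1$. Both maps reverse inclusion, so by Tarski's theorem there is an $A$ with $A=\psi(\varphi(A))$. The set $A\cup\varphi(A)$ is as required.
\end{proof}

\section{From weighted matroid intersection to the minimum-cost Menger theorem}\label{sec:menger}

As in~\cite{ACF}, we use two finite-cycle matroids, obtained by contracting $S$ and $T$ respectively. We add one element for each remaining vertex, which rewards leaving that vertex unused.

\begin{proof}[Proof of Theorem~\ref{thm:menger}, assuming Theorem~\ref{thm:main}]
A vertex of $S\cap T$ can be put into $\L$ as a trivial path, given the value $y=K$, and deleted. So assume that $S\cap T=\emptyset$. We may also delete all edges inside $S$, all edges inside $T$, and all edges of cost greater than $K$.

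Add a new vertex $r$ and an edge $i_v=vr$ for each $v\notin S\cup T$. Obtain $G_1$ by identifying $S$ with $r$, and $G_2$ by identifying $T$ with $r$. Let $M_1,M_2$ be their finite-cycle matroids. Put $w(e)=K-c(e)$ for $e\in E(G)$, and $w(i_v)=K$. By Theorem~\ref{thm:main}, some common forest $I$ is certified by a splitting $w_1,w_2$.

For $v\in V(G)$, let $a(v)$ be the largest $k\le K$ such that $G_1$ has a $v$--$r$ path in $\{w_1\ge k\}$, and let $a(v)=0$ if there is no such path. If $a(v)\ge1$, then by~\eqref{eqn:cert} the path can be taken in $I$. Define $b(v)$ in the same way from $G_2$ and $w_2$. We have $a=K$ on $S$ and $b=K$ on $T$. For any other $v$, we have $a(v)\ge w_1(i_v)$ and $b(v)\ge w_2(i_v)$. Hence $y:=a+b-K$ is non-negative.

We claim that
\begin{equation}\label{eqn:ab}
w_1(uv)\le a(u)\quad\text{and}\quad w_2(uv)\le b(u)\qquad\text{whenever } uv\in E(G).
\end{equation}
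By symmetry it suffices to treat $w_1$. Suppose first that $uv\in I$ and $w_1(uv)>a(u)=:j$. Then $a(v)=j$ as well. So $b(u)$ and $b(v)$ are at least $K-j$, which exceeds $w_2(uv)$. Therefore both $u$ and $v$ are joined to $r$ in $G_2$ by paths in $I-uv$. This contradicts the independence of $I$ in $M_2$.

Now let $uv$ be any edge with $k:=w_1(uv)\ge1$, where we may assume $u\notin S$. By~\eqref{eqn:cert}, some edge of $I\cap\{w_1\ge k\}$ is incident with $u$. It is $i_u$ or an edge of $G$, and in either case $a(u)\ge k$. This proves~\eqref{eqn:ab}.

Let $P=v_0\dots v_m$ be an $S$--$T$ path. By~\eqref{eqn:ab},
\begin{equation}\label{eqn:edge}
K-c(v_{j-1}v_j)\le a(v_j)+b(v_{j-1})\qquad(1\le j\le m).
\end{equation}
Summing, and using $a(v_0)=b(v_m)=K$, we get $mK-c(P)\le y(P)+(m-1)K$. This is (i).

Let $\L$ be the set of $S$--$T$ paths in the forest $I\cap E(G)$, and put $R=\{v: i_v\in I\}$. Each component of this forest has at most one vertex in $S\cup R$ and at most one in $T\cup R$. So the paths in $\L$ are disjoint. If $P\in\L$, then the unique $v_j$--$r$ path of $I$ in $G_1$ runs backwards along $P$, whence $a(v_j)\le w_1(v_{j-1}v_j)$. Similarly $b(v_{j-1})\le w_2(v_{j-1}v_j)$. Thus equality holds in~\eqref{eqn:edge}, giving (ii).

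Finally, let $y(v)>0$, so that $a(v),b(v)\ge1$. Take the $v$--$r$ paths of $I$ in $G_1$ and $G_2$. A common edge would have weight at least $a(v)+b(v)>K$, so there is none. In particular the component of $v$ misses $R$, since otherwise both paths would end in the same edge $i_u$. So one path leads to $S$ and the other to $T$, and together they form a member of $\L$ through $v$.
\end{proof}

\section{From matroid intersection to weighted matroid intersection}\label{sec:weighted}

For a matroid $M$ on $E$ and $u\colon E\to\N$, define
\[
M^u=\bigoplus_{k\in\N}\bigl(M|\{u\ge k\}\bigr)/\{u>k\}.
\]

\begin{lem}\label{thm:graded}
Every independent set of $M^u$ is independent in $M$. If $u$ is bounded on each cocircuit of $M$ and $I$ spans $\{u\ge1\}$ in $M^u$, then $I\cap\{u\ge k\}$ spans $\{u\ge k\}$ in $M$ for every $k\ge1$.
\end{lem}
\begin{proof}
The elements of a circuit of $M$ on which $u$ is least form a dependent set of $M^u$. This gives the first assertion.

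If the second fails for $k$, then some cocircuit $D$ meets $\{u\ge k\}$ and avoids $I\cap\{u\ge k\}$. Choose $f\in D$ with $m:=u(f)$ maximum, so that $m\ge k$. Then $f$ is spanned in $M$ by $(I\cap\{u=m\})\cup\{u>m\}$. This is impossible, because that set avoids $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Consider functions $p\colon E\to\N$ with $p\le w$. We always write $q=w-p$, and likewise $q'=w-p'$ and $q_\alpha=w-p_\alpha$. Call $(p,I)$ \emph{admissible} if $I$ spans $\{p\ge1\}$ in $M_1^p$ and is independent in $M_2^q$. Starting from $(p_0,I_0)=(0,\emptyset)$, we construct admissible $(p_\alpha,I_\alpha)$ with $p_\alpha$ increasing.

\medskip\noindent
\textbf{Successor steps.} Let $(p,I)$ be admissible and put $Q=\{q\ge1\}$. Suppose that $(M_1^p|Q,M_2^q|Q)$ has a non-empty wave $U$, with witness $J$. Let $p'$ equal $p+1$ on $U$ and $p$ elsewhere, and let $I'=J\cup(I\sm U)$. We check that $(p',I')$ is admissible.

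Fix $k\ge1$. Then $\{p'=k\}=A\cup B$, where $A=\{p=k\}\sm U$ and $B=U\cap\{p=k-1\}$. Moreover,
\[
\{p'>k\}=\{p>k\}\cup(U\cap\{p=k\}),\qquad \{p\ge k\}=A\cup\{p'>k\}.
\]
So in $M_1$, the set $I\cap A$ spans $A$ over $\{p'>k\}$, and $J\cap B$ spans $B$ over $A\cup\{p'>k\}$. Hence $I'$ spans $\{p'=k\}$ in $M_1^{p'}$.

Now fix $k\ge0$. Then $\{q'=k\}=A\cup B$, where this time $A=\{q=k\}\sm U$ and $B=U\cap\{q=k+1\}$. Moreover,
\[
\{q'>k\}=\{q>k+1\}\cup(\{q=k+1\}\sm U),\qquad \{q>k\}=B\cup\{q'>k\}.
\]
So in $M_2$, the set $J\cap B$ is independent over $\{q'>k\}$, and $I\cap A$ is independent over $B\cup\{q'>k\}$. Hence $I'$ is independent in $M_2^{q'}$.

\medskip\noindent
\textbf{Limit steps.} Let $p$ be the pointwise supremum of the earlier $p_\alpha$. Let $\alpha(e)$ be the least $\alpha$ with $p_\alpha(e)=p(e)$, and put $I=\{e: e\in I_{\alpha(e)}\}$.

Fix $k\ge1$. We show by induction on $\alpha=\alpha(e)$ that each $e\in\{p=k\}$ is spanned in $M_1$ by $(I\cap\{p=k\})\cup\{p>k\}$. We know that $e$ is spanned by $(I_\alpha\cap\{p_\alpha=k\})\cup\{p_\alpha>k\}$. Consider an element $f$ of this set. Either $p(f)>k$, or $p(f)=k$ and $\alpha(f)\le\alpha$. In the latter case, $f\in I$ or $\alpha(f)<\alpha$. This completes the induction.

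Suppose that $I$ is dependent in $M_2^q$. Then for some $k$, there is a circuit $C$ of $M_2$ contained in $(I\cap\{q=k\})\cup\{q>k\}$ that meets $\{q=k\}$. Let $\alpha$ be the least value of $\alpha(e)$ on $C\cap\{q=k\}$. The elements attaining this value lie in $I_\alpha\cap\{q_\alpha=k\}$, and all other elements of $C$ lie in $\{q_\alpha>k\}$. So $I_\alpha$ is dependent in $M_2^{q_\alpha}$, a contradiction. Thus $(p,I)$ is admissible.

\medskip\noindent
\textbf{The final step.} Since $p_\alpha$ increases at every successor step, we reach an admissible $(p,I)$ such that $(M_1^p|Q,M_2^q|Q)$ has no non-empty wave. This pair has the intersection property by hypothesis, so it is matchable by Lemma~\ref{thm:waves}(ii). Hence some common independent set of $M_1^p$ and $M_2^q$ spans $\{q\ge1\}$ in $M_2^q$. A suitable subset of $I$ is a common independent set that spans $\{p\ge1\}$ in $M_1^p$. Both matroids are mixed, so Lemma~\ref{thm:CB} gives one common independent set with both properties. By Lemma~\ref{thm:graded}, it is independent in $M_1$ and $M_2$ and is certified by the splitting $p,q$.
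\end{proof}

\section{From countable to arbitrary matroids}\label{sec:cardinal}

Fix an uncountable set $E_0$. Until the proof of Theorem~\ref{thm:main} at the end of this section, all pairs consist of finitary matroids on subsets of $E_0$. We decompose them along elementary submodels, a technique used for matroids in~\cite{BJ}. For the set theory involved, see~\cite{Jech}.

Let $\PP$ be the forcing of finite partial maps $\omega\to E_0$, and let $V[G]$ be a generic extension by $\PP$. In $V[G]$, the set $E_0$ is countable. A finitary matroid is determined by its finite independent sets, so each of our pairs is also a pair in $V[G]$, and the formation of minors is absolute. The forcing is weakly homogeneous. Hence a statement about ground model objects has the same truth value in every $V[G]$. Likewise, a subset of a ground model set that is definable in $V[G]$ from ground model parameters lies in $V$.

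Call a pair \emph{absolutely unhindered} if it is unhindered in $V[G]$. We shall show first that such pairs are matchable in $V$, and then deduce the same for all unhindered pairs.

\subsection{Reduced hindrances}

A hindrance of $(M/Y,N/Y)$ is called a \emph{hindrance over} $Y$. Each of the following \emph{moves} turns a hindrance $(U,J,x)$ over $Y$ into another one.
\begin{enumerate}[(M1)]
\item Replace $x$ by any $x'\in U\sm J$ such that $J+x'$ is independent in $N.U$.
\item Choose $f\in J$ in the fundamental circuit of $x$ in $M/Y$, and replace $(J,x)$ by $(J+x-f,f)$.
\end{enumerate}
Both moves are reversible. A \emph{root} is an element that occurs as the third entry after finitely many moves. The hindrance is \emph{reduced} if every element of $U$ is a root. Moves preserve this property.

\begin{lem}\label{thm:reduced}
If there is a hindrance over $Y$, then there is a reduced one.
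\end{lem}
\begin{proof}
Let $R$ be the set of roots of $(U,J,x)$, and let $(U,J',x')$ range over the hindrances reached by moves. Every $J'$ satisfies $J'\sm R=J\sm R$. The fundamental circuit of $x'$ in $M/Y$ lies in $R$. So the span of $J'\cap R$ in $M/Y$ never changes, and it contains $R$.

Let $y\in U\sm(R\cup J)$. Since (M1) never makes $y$ a root, every $J'$ spans $y$ in $N.U$. Let $C$ be the minimal subset of $J$ that does so, and suppose that $C$ meets $R$. Then some sequence of moves removes an element of $C$. Let $f$ be the first one removed, and let $J'$ be the resulting set. The independent set $J'+f$ contains $C$, so $J'$ does not span $y$, a contradiction.

Thus $J\sm R$ spans $U\sm R$ in $N.U$. It follows that $(R,J\cap R,x)$ is a hindrance over $Y$ with the same moves, and hence a reduced one.
\end{proof}

\subsection{Hindrances over stationarily many sets}

The next lemma plays the role of the arguments about popular vertices in~\cite{AB}.

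\begin{lem}\label{thm:stationary}
Let $(M,N)$ be a pair on $E$, and let $\mu\le|E|$ be a regular uncountable cardinal. If $(M/Y,N/Y)$ is hindered for a stationary set of $Y\in[E]^{<\mu}$, then $(M,N)$ is hindered. The same holds with `hindered in $V[G]$' in both places.
\end{lem}
\begin{proof}
We treat both assertions together for as long as possible. Hindrances are taken in $V$ for the first and in $V[G]$ for the second. Clubs always lie in $V$, and a \emph{small} set is a member of $[E]^{<\mu}$ as computed in $V$. Closures and ranks refer to $M$.

\medskip\noindent
\textbf{Strings.} Let $\C$ be a club. A \emph{string in} $\C$ is a finite, possibly empty, sequence $(Y_i,U_i,J_i,x_i,S_i)_{1\le i\le m}$ such that
\begin{itemize}
\item $Y_i\in\C$, and $(U_i,J_i,x_i)$ is a reduced hindrance over $Y_i$;
\item $S_i$ is a finite subset of $J_i+x_i$;
\item $Y_i\cup S_i\subseteq Y_{i+1}$ for $i<m$.
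\end{itemize}
Its \emph{trace} is $\bigcup_i S_i$. It is \emph{above} $Z$ if $Z\subseteq Y_i$ for all $i$.

For finite $F\subseteq E$, let $k(F,\C)$ be the minimum of $\rk(F\mid\Pi)$ over the traces $\Pi$ of strings in $\C$. By homogeneity, this function lies in $V$ in both cases. Choose a club $\C_F$ that maximizes $k(F,\C)$, and call the maximum $k(F)$. Then $k(F,\C)=k(F)$ for every club $\C\subseteq\C_F$. Let $\C^*$ be the club of all $Y$ such that $Y\in\C_F$ for each finite $F\subseteq Y$. From now on, all strings are in $\C^*$.

A \emph{task} is a pair $(F,Z)$ with $F$ finite, $Z$ small and $F\subseteq Z$. Every string above $F$ is in $\C_F$, so its trace satisfies $\rk(F\mid\Pi)\ge k(F)$. We say that $\Pi$ \emph{serves} $(F,Z)$ if it is the trace of a string above $Z$ and $\rk(F\mid\Pi)=k(F)$. Every task is served by strings above any prescribed small set $Z'$, because the members of $\C^*$ containing $Z\cup Z'$ form a club inside $\C_F$.

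Say that a set $J$ \emph{secures} an element $e$ if there are a finite $A\subseteq J$ and tasks $t_1,\dots,t_r$ such that $e\in\cl(A\cup\Pi_1\cup\dots\cup\Pi_r)$ whenever each $\Pi_j$ serves $t_j$. We claim that
\begin{equation}\label{eqn:secure}
\text{if $(U,J,x)$ is a reduced hindrance over $Y\in\C^*$, then $J$ secures each $e\in U$.}
\end{equation}

To see this, take a sequence of moves through $(J^i,x^i)$, $0\le i\le n$, from $(J,x)$ to $x^n=e$. Choose finite sets $A\subseteq J$ and $F\subseteq Y$ such that $A$ contains every $x^i$ that lies in $J$, and every $x^i$ lies in $\cl(A\cup F)$. Put $A'=A\cup\{x^0,\dots,x^n\}$ and $A^i=J^i\cap A'$. Then $A^i$ is independent over $F$, has size $|A|$, and lies in $\cl(A\cup F)$. Hence $x^i\in\cl(A^i\cup F)$. Also $A^i\subseteq A\cup\{x^0,\dots,x^{i-1}\}$.

Let $\Pi$ serve the task $(F,Y\cup A')$. Putting $(Y,U,J^i,x^i,A^i+x^i)$ in front of its string gives another string above $F$. Therefore
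\[
\rk(F\mid\Pi\cup A^i+x^i)\ge k(F)=\rk(F\mid\Pi)\ge\rk(F\mid\Pi\cup A^i).
\]
By~\eqref{eqn:rank}, $x^i\in\cl(\Pi\cup A^i)$. Induction on $i$ now gives $x^i\in\cl(\Pi\cup A)$, which proves~\eqref{eqn:secure}.

\medskip\noindent
\textbf{Patches.} A \emph{patch} is a pair of sets $(U,J)$ such that $J\subseteq U$ is independent in $N.U$ and secures every element of $U$. If $(U,J)$ and $(U',J')$ are patches, then so is
\[
(U,J)*(U',J'):=\bigl(U\cup U',\;J'\cup(J\sm U')\bigr).
\]
Independence follows from Lemma~\ref{thm:override}. The discarded elements of $J$ lie in $U'$, so they are secured by $J'$.

Given a string, apply $*$ to the patches $(U_i,J_i+x_i)$ in order. No element of $S_i$ is discarded, since $S_i\subseteq Y_j$ and $Y_j\cap U_j=\emptyset$ for $j>i$. Downward induction on $i$ shows that each $U_i$ is spanned by the resulting set together with $Y_m$. We obtain:
\begin{enumerate}[(P)]
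\item For every task and every small $Z'$, there is a patch $(U,J)$ with $U\cap Z'=\emptyset$ such that some subset of $J$ serves the task and $U\subseteq\cl(J\cup Y)$ for some small $Y$.
\end{enumerate}
By stationarity and Lemma~\ref{thm:reduced}, we may also fix a reduced hindrance $(U_0,J_0,x_0)$ over some $Y_0\in\C^*$. Then $(U_0,J_0)$ is a patch.

It now suffices to find sets $J^*\subseteq U^*$ and an element $x_0\in U^*\sm J^*$ such that $J^*$ spans $U^*$ and $J^*+x_0$ is independent in $N.U^*$. Shrinking $J^*$ to a base then gives a hindrance of $(M,N)$.

\medskip\noindent
\textbf{The construction in $V[G]$.} List $E$ as $e_0,e_1,\dots$, with every element occurring infinitely often. We maintain a patch $(U,J)$, starting with $(U_0,J_0)$, and a growing finite set $P\subseteq J$ of protected elements. Throughout, $x_0\notin J$ and $J+x_0$ is independent in $N.U$.

At step $n$, if $e_n\in U$, choose $A\subseteq J$ and tasks that show $e_n$ to be secured, and add $A$ to $P$. For each of these tasks in turn, take a patch $(U',J')$ from (P) with $Z'=P+x_0$. Replace $(U,J)$ by $(U,J)*(U',J')$, and add the serving set to $P$. The invariants persist by Lemma~\ref{thm:override}, and at the end of the step $e_n\in\cl(P)$.

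Let $U^*$ and $J^*$ be the unions of all the sets $U$ and $P$, respectively. Then $J^*$ spans $U^*$. Every finite subset of $J^*+x_0$ is independent in some $N.U$, and hence in $N.U^*$.

\medskip\noindent
\textbf{The construction in $V$.} Let $\theta$ be a large regular cardinal. We build an increasing continuous chain $(\fN_\alpha)_{1\le\alpha\le\mu}$ of elementary submodels of $H(\theta)$ containing $(M,N)$, with $|\fN_\alpha|<\mu$ for $\alpha<\mu$. Put $X_\alpha=E\cap\fN_\alpha$, $X_0=\emptyset$ and $X_{\mu+1}=E$.

Along with the chain, we choose patches $(U_\alpha,J_\alpha)$ and small sets $Y_\alpha$ for $\alpha<\mu$, such that
\[
U_\alpha\cap X_\alpha=\emptyset\qquad\text{and}\qquad U_\alpha\subseteq\cl(J_\alpha\cup Y_\alpha).
\]
The first of these has been fixed above. Each later one is empty or comes from (P) with $Z'=X_\alpha$. We put into $\fN_{\alpha+1}$ the sets $U_\alpha,J_\alpha,Y_\alpha$, the elements of $Y_\alpha+x_0$ and of the serving set, and a function that assigns to each element of $U_\alpha$ a finite set and tasks showing it to be secured. The elements of $U_\alpha\cap X_{\alpha+1}$ give rise to fewer than $\mu$ tasks. As $\mu$ is regular, we can arrange that each of these tasks is served at a later step.

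Let $U^*=\bigcup_\alpha U_\alpha$. For $e\in U^*$, define $\beta(e)\le\mu$ by $e\in X_{\beta(e)+1}\sm X_{\beta(e)}$. If $\beta(e)<\mu$ and $e\in U_{\beta(e)}$, put $\alpha(e)=\beta(e)$. Otherwise let $\alpha(e)$ be the least $\alpha$ with $e\in U_\alpha$; then $\alpha(e)<\beta(e)$. Put
\[
J^*=\{e\in U^*: e\in J_{\alpha(e)}\}.
\]
Note that $x_0\notin J^*$ and that $J_\alpha\cap X_{\alpha+1}\subseteq J^*$ for all $\alpha$.

\smallskip
\emph{The set $J^*$ spans $U^*$.} It contains all the serving sets, and also the finite sets assigned to the elements of $U_\alpha\cap X_{\alpha+1}$. So it spans $U_\alpha\cap X_{\alpha+1}$ for every $\alpha$.

For the remaining $e\in U^*$, we use lexicographic induction on $(\beta,\alpha)=(\beta(e),\alpha(e))$, where $\alpha<\beta$. There are finite sets $A\subseteq J_\alpha$ and $F\subseteq Y_\alpha$ with $e\in\cl(A\cup F)$, and by elementarity we may take $A\subseteq X_{\beta+1}$. Again by elementarity, some finite $B\subseteq U_\alpha\cap X_{\alpha+1}$ satisfies $\rk(F\mid B)=\rk(F\mid U_\alpha)$. Then $e\in\cl(A\cup B)$ by~\eqref{eqn:rank}. We already know that $B\subseteq\cl(J^*)$. Each $f\in A$ lies in $J^*$, or lies in $U_\beta\cap X_{\beta+1}$ with $\beta<\mu$, or precedes $e$ in the induction. So $e\in\cl(J^*)$.

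\smallskip
\emph{The set $J^*+x_0$ is independent in $N.U^*$.} For this paragraph, regard $x_0$ as an element of $J_0$. We first note that
\begin{equation}\label{eqn:over}
J_\alpha\sm X_\beta\text{ is independent in $N$ over }X_\beta\cup(E\sm U_\alpha)\qquad(\alpha\le\beta).
\end{equation}
For $\alpha=\beta$, this holds because $U_\alpha\cap X_\alpha=\emptyset$. For $\alpha<\beta$, extend $J_\alpha$ to a base $B\in\fN_\beta$ of $N.U_\alpha$. Fundamental circuits are finite, so $B\cap X_\beta$ spans $U_\alpha\cap X_\beta$ in $N.U_\alpha$. This gives~\eqref{eqn:over}.

Suppose that $C\subseteq J^*+x_0$ is a circuit of $N.U^*$. Let $\beta$ be the largest value of $\beta(e)$ on $C$. Among the values $\alpha(e)$ on $C\sm X_\beta$, let $\alpha$ be $\beta$ if this value occurs, and the least one otherwise. Then $(C\sm X_\beta)\cap U_\alpha$ is a non-empty subset of $J_\alpha$. It is dependent over $X_\beta\cup(E\sm U_\alpha)$, contradicting~\eqref{eqn:over}.
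\end{proof}

\subsection{The induction on cardinality}

Fix a sufficiently large regular $\theta$. A \emph{model} is an elementary submodel $\fM$ of $H(\theta)$ with $\PP\in\fM$ and $|\fM|\subseteq\fM$.

\begin{lem}\label{thm:reflect}
Let $(M,N)$ be a pair on $E$ that belongs to a model $\fM$, and let $X=E\cap\fM$. If $(M,N)$ is unhindered, or absolutely unhindered, then so is $(M/X,N/X)$.
\end{lem}
\begin{proof}
We may assume that $E\not\subseteq\fM$. Let $\delta$ be the least ordinal outside $\fM$. Then $\delta<|E|\in\fM$. Let $\mu\le|E|$ be the least ordinal in $\fM$ above $\delta$. Every set of size less than $\mu$ that belongs to $\fM$ has size less than $\delta$, and so is a subset of $\fM$. It follows that $\mu$ is a regular uncountable cardinal. Moreover $|X|\le\delta<\mu$, so $X$ belongs to every club of $[E]^{<\mu}$ that lies in $\fM$.

Suppose that $(M/X,N/X)$ is hindered, in $V$ or in $V[G]$ respectively. The set of all $Y\in[E]^{<\mu}$ with this property lies in $\fM$ and meets every club in $\fM$. By elementarity it is stationary, and Lemma~\ref{thm:stationary} gives a contradiction.
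\end{proof}

\begin{lem}\label{thm:induction}
Let $\mathcal K$ be a class of pairs, each of which is matchable in $V[G]$. Suppose that $(M/X,N/X)\in\mathcal K$ whenever $(M,N)\in\mathcal K$ and $X$ is the intersection of its ground set with a model containing it. Then every pair in $\mathcal K$ is matchable in $V$.
\end{lem}
\begin{proof}
We prove the following by induction on infinite cardinals $\lambda\le|E_0|$.

\smallskip\noindent
{\sl If $(M,N)\in\mathcal K$ has ground set $E$, and $Z\subseteq H(\theta)$ has size at most $\lambda$, then there is a model $\fM\supseteq Z$ of size $\lambda$ containing $(M,N)$ such that the restriction of $(M,N)$ to $E\cap\fM$ is matchable.}

\smallskip\noindent
The lemma is the case $\lambda=|E_0|$, $Z=E$.

For $\lambda=\omega$, take any countable model $\fM\supseteq Z$ containing $(M,N)$. It contains a name $\dot I$ for a base of $N$ that is independent in $M$. Let $g$ be a filter meeting all dense subsets of $\PP$ that lie in $\fM$. Let $I$ consist of those $e\in E\cap\fM$ that some condition in $g$ forces into $\dot I$. Every finite subset of $I$ is common independent. For $e\in E\cap\fM$, densely many conditions force a specific finite subset of $\dot I$ to span $e$ in $N$. So $I$ is a base of $N|(E\cap\fM)$.

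For $\lambda>\omega$, write $Z=\{z_\alpha:\alpha<\lambda\}$. We build an increasing continuous chain of models $\fM_\alpha$, $\alpha\le\lambda$, with $|\fM_\alpha|=\max(|\alpha|,\omega)$. Put $X_\alpha=E\cap\fM_\alpha$. Obtain $\fM_0$ from the case $\lambda=\omega$. Obtain $\fM_{\alpha+1}$ by applying the induction hypothesis to $(M/X_\alpha,N/X_\alpha)\in\mathcal K$ and the set $\fM_\alpha\cup\{z_\alpha,\alpha\}$.

This gives a base of $N|X_0$ that is independent in $M$. For each $\alpha$, it also gives a base of $(N|X_{\alpha+1})/X_\alpha$ that is independent in $M/X_\alpha$. As the matroids are finitary, the union of all these sets is a base of $N|X_\lambda$ and is independent in $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finitary}]
An absolutely unhindered pair is matchable in $V[G]$, by Theorem~\ref{thm:joo} and Lemma~\ref{thm:waves}(ii) applied there. So Lemmas~\ref{thm:reflect} and~\ref{thm:induction} show that
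\begin{equation}\label{eqn:abs}
\text{every absolutely unhindered pair is matchable in $V$.}
\end{equation}

Next, let $(M,N)$ be unhindered in $V$, with ground set $E$. Let $W$ be the largest wave of $(N,M)$ in $V[G]$, and put $U=E\sm W$. By homogeneity, $W\in V$. By Lemma~\ref{thm:waves}(iii), the pair $(N/W,M\sm W)=(N.U,M|U)$ is absolutely unhindered. So by~\eqref{eqn:abs}, there is in $V$ a base $J$ of $M|U$ that is independent in $N.U$. Since $(M,N)$ is unhindered, $J$ is a base of $N.U$.

In $V[G]$, the wave $W$ provides a base of $N|W$ that is independent in $M/U$. Its union with $J$ shows that $(M,N)$ is matchable in $V[G]$. Lemmas~\ref{thm:reflect} and~\ref{thm:induction} now apply to the class of unhindered pairs, and show that each of them is matchable in $V$.

Finally, let $(M,N)$ be any pair on $E_0$, and let $W$ be its largest wave. Then $(M/W,N\sm W)$ is unhindered, and hence matchable. This says that $E_0\sm W$ is a wave of $(N,M)$. By Lemma~\ref{thm:waves}(i), $(M,N)$ has the intersection property.
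\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The classes of finitary and of cofinitary matroids are both closed under minors and direct sums. Two finitary matroids have the intersection property by Theorems~\ref{thm:joo} and~\ref{thm:finitary}. Two cofinitary matroids then have it by Lemma~\ref{thm:waves}(iv). A finitary and a cofinitary matroid have it by~\cite{ACF}. So Theorem~\ref{thm:reduction} applies.
\end{proof}

\section{The hypotheses on the weights}\label{sec:weights}

\begin{proof}[Proof of Corollary~\ref{thm:strong}]
Let $I$ be certified by $w_1,w_2$, and let $A=\{w_i\ge k\}$ for some $i$ and some $k\ge1$. Then $I\cap A$ is a base of $M_i|A$, and $I'\cap A$ is independent in $M_i$. So
\[
|(I'\sm I)\cap A|\le|(I\sm I')\cap A|
\]
whenever the right-hand side is finite. Summing over $i$ and $k$ gives the first assertion. For the second, apply the first to $\lceil w/\varepsilon\rceil$.
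\end{proof}

The second example below is in the spirit of the example with irrational weights in~\cite{ABGS}.

\begin{proof}[Proof of Proposition~\ref{thm:sharp}]
The matchings of a bipartite graph are the common independent sets of two finitary partition matroids. In an infinite star with edge weights $1,2,3,\dots$, every matching can be improved by a finite change. This proves the first part.

For the second, let $\gamma=\sqrt2-1$, and let $s_j$ be the fractional part of $j\gamma$. For each $n\ge1$, take a separate path $Q_n=x_0y_0x_1y_1\dots x_ny_n$, and join one common vertex $z$ to the first vertex of every $Q_n$. The edges $x_jy_j$ and the edges at $z$ have weight $3$. The edge $y_{j-1}x_j$ has weight $3+s_j-s_{j-1}$, which is $3+\gamma$ or $2+\gamma$.

Put $\sigma_n=\max_{j\le n}s_j$. Assign the non-negative values $3+s_j-\sigma_n$ to $x_j$, $\sigma_n-s_j$ to $y_j$, and $\sigma_n$ to $z$. The weight of each edge of $Q_n+z$ is the sum of the values at its ends. Hence a matching of $Q_n$ has weight at most $3(n+1)$, and a matching of $Q_n+z$ has weight at most $3(n+1)+\sigma_n$. The first bound is attained by the perfect matching of $Q_n$. The second is attained by shifting that matching towards $z$, up to an index $j$ with $s_j=\sigma_n$.

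The numbers $\sigma_n$ are less than $1$ and tend to $1$. So every matching can be improved by changing it on at most two of the paths, moving $z$ to one with larger $\sigma_n$.
\end{proof}

Capacities are a different matter from weights, and Proposition~\ref{thm:sharp} says nothing against real capacities. Our argument does not cover them, because Theorem~\ref{thm:joo} has no real-valued counterpart known to us.

\begin{que}
Does Edmonds' intersection theorem for real-valued polymatroids, stated through complementary slackness, hold on infinite ground sets when only finite sets impose constraints?
\end{que}

\end{document}
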